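\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\bn}{\mathbf n}
\newcommand{\one}{\mathbf 1}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\arsinh}{\operatorname{arsinh}}

\title[The Entropy of Nearly Circular Stadia]{The Entropy of Nearly Circular Stadia\\ and the Square-Root Law for Billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

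\begin{abstract}
We determine how the metric entropy of the Bunimovich stadium vanishes as the table becomes a disc. If the caps have radius $1$ and the flat sides have length $\ell$, the billiard map has entropy
$2\sqrt{\ell/\pi}+\frac{\ell}{2\pi}\log\frac{\pi}{\ell}-B\ell+o(\ell)$,
where $B$ is a convergent sum over the resonances of the circular billiard. The first term is the exact form of the square-root law observed numerically by Benettin in 1984. The expansion extends to the unit neighbourhood of any small convex polygon. We also prove the square-root law, with its constant, for dispersing tables close to a rational or ergodic polygon.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Chaotic billiards are among the classical Hamiltonian systems for which positive metric entropy can be proved. This goes back to Sinai~\cite{Si70} for dispersing tables and to Bunimovich~\cite{Bu79} for the stadium. Much less is known about the value of the entropy. It is expressed through an infinite continued fraction that depends on the whole past of an orbit, and in general it can only be evaluated numerically.

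It is therefore natural to look for asymptotic formulas when the table degenerates. For the periodic Lorentz gas with small scatterers, the leading term was proved by Chernov~\cite{Ch91} and the constant term, in the plane, by Boca and Zaharescu~\cite{BZ07}. In that regime a typical collision is strongly expanding, and the continued fraction is dominated by its first term.

The opposite regime is that of a chaotic table close to an integrable one. Following his experiments with Strelcyn on the stadium~\cite{BS78}, Benettin~\cite{Be84} computed the Lyapunov exponent in three families of billiards that are integrable for $\varepsilon=0$ and chaotic for $\varepsilon>0$. In each of them he found a power law with exponent $1/2$, for which he proposed a heuristic explanation. For the stadium with flat sides of length $\ell$, Wojtkowski~\cite{Wo86} proved a lower bound of order $\sqrt\ell$. Chernov~\cite{Ch91} then found the order of magnitude of the entropy in several degenerations of the stadium, this one included; see also the survey~\cite{Ch97}. We know of no earlier proof that the entropy divided by $\sqrt\ell$ has a limit, and of no determination of the subsequent terms. The difficulty is that about $\ell^{-1/2}$ terms of the continued fraction contribute, and over that many collisions the orbit no longer follows the circular billiard.

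Here we settle this problem. Our first main result concerns the unit neighbourhood of a convex polygon of small perimeter $L$, the stadium being the case of a segment, with $L=2\ell$. It states that the entropy of the billiard map is
\[
\sqrt{\frac{2L}{\pi}}+\frac{L}{4\pi}\log\frac{2\pi}{L}-\frac{\mathcal R}{\pi}\,L+o(L).
\]
The first term comes from averaging over the fast rotation along the boundary, and the second from the rare collisions with the flat sides. Both depend on the polygon only through its perimeter. The constant $\mathcal R$ depends on its shape and is a sum of pendulum integrals, one for each rational rotation number. Our second main result is an abstract criterion for the square-root law. We use it for dispersing tables close to a polygon, where the entropy of the flow turns out to be asymptotic to the square root of the total curvature divided by the area.

The proofs are based on the skew-product by which the derivative acts on positive slopes. Its fibres are contracted, although only at a rate of order $\sqrt L$, and its invariant section is the continued fraction of Sinai and Bunimovich. Integrating the invariance equation gives the second moment of the expansion rate, as in the entropy bound of Freire and Ma\~n\'e~\cite{FM82}. The entropy is then obtained from the variance of the section, which we show to be concentrated near resonances. The flat sides are treated separately, by proving that collisions with them do not cluster. We also use Wojtkowski's inequality for positive matrices~\cite{Wo85}. The description of the nearly circular stadium by a discontinuous twist map, which underlies our equation~\eqref{eq.drift}, is familiar in the physics literature~\cite{BCL96}.

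Section~\ref{se.setup} contains the statements. In Section~\ref{se.section} we construct the invariant section, prove the abstract criterion, and split the entropy into a contribution of the arcs and one of the flat sides. These are computed in Sections~\ref{se.arcs} and~\ref{se.flats}. The last two sections treat the stadium and the dispersing tables.

\part{General Theory}

This part studies products of positive shears over a measure-preserving map, first in general and then for billiards in rounded polygons. None of the arguments uses ergodicity or mixing of the perturbed system.

\section{Setup and Main Results}\label{se.setup}

Given an invertible map $f$ preserving a probability measure $\mu$, we write $\E$ for the integral with respect to $\mu$, and $\E[\varphi;Y]=\int_Y\varphi\,d\mu$. For a function $\varphi$ on the phase space we set $\varphi_n=\varphi\circ f^n$ and $S_n\varphi=\varphi_0+\dots+\varphi_{n-1}$. Let $\T=\R/2\pi\mathbb Z$.

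\subsection{Rounded Polygons}
Fix a convex polygon $P$ of perimeter $1$, with the origin in its relative interior. We allow a segment of length $1/2$, regarded as a polygon with two sides. For $L>0$, let
\[
Q_L=LP+\mathbb D,
\]
where $\mathbb D$ is the closed unit disc. The boundary of $Q_L$ consists of arcs of unit circles, of total length $2\pi$, and of flat sides, of total length $L$. A collision is described by the arc length $r$ and by the angle $\theta\in(0,\pi)$ between the outgoing velocity and the positively oriented tangent. The billiard map $f$ is a homeomorphism of $\Omega=\partial Q_L\times(0,\pi)$ that preserves
\[
d\mu=\frac{\sin\theta\,dr\,d\theta}{2(2\pi+L)}.
\]
We denote by $h(L)$ the entropy of $(f,\mu)$.

\subsection{Resonances}\label{sse.res}
Let $\bn(\psi)=(\cos\psi,\sin\psi)$ and consider the normalised support function of $P$ and its averages,
\[
V(\psi)=2\pi\max_{c\in P}c\cdot\bn(\psi),\qquad
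V_q(\phi)=\frac1q\sum_{j=0}^{q-1}V\Bigl(\phi+\frac{2\pi j}{q}\Bigr),\quad q\ge2.
\]
These functions are nonnegative, have finitely many zeros, and have mean $1$ by Cauchy's perimeter formula. They are Lipschitz and piecewise trigonometric. The \emph{corners} of $V$ are the directions of the outer normals to the sides of $P$, and $V'$ jumps upwards at each of them.

Consider the pendulum
\begin{equation}\label{eq.pend}
\dot\phi=\eta,\qquad \dot\eta=-V_q'(\phi).
\end{equation}
Call $(\phi,\eta)\in\T\times\R$ \emph{regular} if the energy $\eta^2/2+V_q(\phi)$ is not a value of $V_q$ at a corner or a critical point. Almost every point is regular. The solution through a regular point crosses corners with nonzero speed, and it is periodic and nonconstant. Along this solution, the Riccati equation
\begin{equation}\label{eq.ric}
\dot z=V_q(\phi(t))-z^2
\end{equation}
has exactly one bounded nonnegative solution on $(-\infty,0]$. It is obtained as the increasing limit of the solutions with $z(-T)=0$. For uniqueness, note that such a solution has $\int_{-\infty}^0z^2\,dt=\infty$, hence $\int_{-\infty}^0z\,dt=\infty$, while the difference of two solutions $z,\tilde z$ decays at rate $z+\tilde z$. Let $Z_q(\phi,\eta)$ be the value of this solution at $t=0$, and set
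\begin{equation}\label{eq.R}
\mathcal R(P)=\frac1{8\pi}\sum_{q\ge2}\ \sum_{\substack{0<a<q\\ \gcd(a,q)=1}}\sin\frac{\pi a}{q}\iint_{\T\times\R}(Z_q-1)^2\,d\phi\,d\eta.
\end{equation}

\subsection{Shear Cocycles}
Let $f$ be any invertible map preserving a probability measure, and let $b,k\ge0$ be integrable. The \emph{shear cocycle} $(b,k)$ is given by
\[
A=\begin{pmatrix}1&0\\ k&1\end{pmatrix}\begin{pmatrix}1&b\\ 0&1\end{pmatrix},
\]
and the integral of its top Lyapunov exponent is
\[
\Lambda(b,k)=\inf_{n\ge1}\frac1n\,\E\log\|A_{n-1}\cdots A_0\|.
\]
Since all entries are nonnegative, $\Lambda$ is nondecreasing in $b$ and $k$. Exchanging infima shows that $\Lambda(b,k+\sigma)\downarrow\Lambda(b,k)$ as the constant $\sigma$ decreases to $0$.

We shall consider families $(b^\varepsilon,\varepsilon\kappa^\varepsilon)$ of shear cocycles, over systems that may depend on $\varepsilon>0$, under the following assumptions.
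\begin{enumerate}[label=\textbf{(A\arabic*)},ref=(A\arabic*)]
\item\label{as.1} \emph{The functions $b^\varepsilon$ are uniformly bounded, and $\E b^\varepsilon\to\beta>0$ as $\varepsilon\to0$.}
\item\label{as.2} \emph{There exists $\gamma>0$ such that}
\[
\inf_{n\ge1}\ \limsup_{\varepsilon\to0}\ \frac1n\,\E\bigl|S_n(\kappa^\varepsilon-\gamma b^\varepsilon)\bigr|=0.
\]
\end{enumerate}

\subsection{Main Results}
We begin with the expansion of the entropy near the circle.

\begin{maintheorem}\label{th.A}
For every $P$ as above, $\mathcal R(P)$ is finite and
\[
h(L)=\sqrt{\frac{2L}{\pi}}+\frac{L}{4\pi}\log\frac{2\pi}{L}-\frac{\mathcal R(P)}{\pi}\,L+o(L)\qquad\text{as }L\to0.
\]
\end{maintheorem}

The second result gives only the leading term, but it asks for very little information on the base dynamics.

\begin{maintheorem}\label{th.B}
If \ref{as.1} and \ref{as.2} hold, then $\Lambda(b^\varepsilon,\varepsilon\kappa^\varepsilon)/\sqrt\varepsilon\to\beta\sqrt\gamma$ as $\varepsilon\to0$.
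\end{maintheorem}

\section{Invariant Section}\label{se.section}

\subsection{Slopes}
A shear cocycle acts on the slopes $u=y/x\in[0,\infty]$ by the increasing fibre maps $u\mapsto k+u/(1+bu)$. We start from the slope $0$ at time $-n$ and iterate up to time $0$. The result increases with $n$, and we denote its limit by $u$. It satisfies
\begin{equation}\label{eq.inv}
u_1=k+\frac{u}{1+bu}.
\end{equation}

\begin{lemma}\label{le.section}
Assume that $k>0$ and that almost every point has $b_{-j}>0$ for some $j\ge1$. Then $0<u<\infty$ almost everywhere, and the following hold for $m\ge1$.
\begin{enumerate}
\item $k_{-1}\le u\le\bigl(\sum_{j=1}^mb_{-j}\bigr)^{-1}+\sum_{j=1}^mk_{-j}$.
\item If a second shear cocycle agrees with $(b,k)$ at times $-m,\dots,-1$, then its section differs from $u$ at time $0$ by at most $\bigl(\sum_{j=1}^mb_{-j}\bigr)^{-1}$.
\item $\Lambda(b,k)=\E\log(1+bu)$.
\end{enumerate}
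\end{lemma}

\begin{proof}
The map $u\mapsto u/(1+bu)$ is increasing and $1$-Lipschitz, and it sends $1/t$ to $1/(t+b)$. This gives (1) by induction, and hence $0<u<\infty$.

The matrix $(a_{ij})=A_{-1}\cdots A_{-m}$ has $a_{11}\ge1$ and $a_{12}\ge\sum_jb_{-j}$. It maps $[0,\infty]$ onto an interval of length $1/(a_{11}a_{12})$, which proves (2).

Finally, $A_{n-1}\cdots A_0$ maps $(1,u)$ to $e^{S_n\log(1+bu)}(1,u_n)$. The norm of this vector is comparable to that of the matrix, uniformly in $n$, because $u>0$. Since $\frac1n\log(1+u_n)\to0$ in measure, (3) follows from the ergodic theorem.
\end{proof}

\begin{lemma}\label{le.upper}
Every shear cocycle satisfies $\Lambda(b,k)\le\sqrt{\E b\,\E k}$. If $b$ is as in Lemma~\ref{le.section} and $\sigma>0$ is constant, then
\[
0\le\Lambda(b,k+\sigma)-\Lambda(b,k)\le\sqrt{\sigma\,\E b}.
\]
\end{lemma}

\begin{proof}
A diagonal conjugacy replaces $(b,k)$ by $(tb,k/t)$, and a shear with entry $a\ge0$ has norm at most $e^{a/2}$. Thus $\Lambda\le(t\,\E b+\E k/t)/2$, and we minimise over $t>0$.

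The functions $u/(1+bu)$ and $\log(1+bu)$ are subadditive in $u$. By the construction of the section and Lemma~\ref{le.section}(3), it follows that $\Lambda(b,k+\sigma)\le\Lambda(b,k)+\Lambda(b,\sigma)$ when $k>0$. For general $k$, apply this to $k+\sigma'$ and let $\sigma'\downarrow0$.
\end{proof}

\subsection{The Square-Root Law}
\begin{proof}[Proof of Theorem~\ref{th.B}]
We omit the superscript $\varepsilon$. The assumptions imply $\E\kappa\to\gamma\beta$, so the upper bound follows from Lemma~\ref{le.upper}.

For the lower bound we use Wojtkowski's inequality~\cite{Wo85}. A nonnegative matrix $(a_{ij})$ of determinant $1$ multiplies the form $xy$ on the positive quadrant by at least
\[
\bigl(\sqrt{a_{11}a_{22}}+\sqrt{a_{12}a_{21}}\bigr)^2=\exp\bigl(2\arsinh\sqrt{a_{12}a_{21}}\bigr),
\]
as one sees by expanding and applying the arithmetic--geometric mean inequality. For $A_{n-1}\cdots A_0$ we have $a_{12}\ge S_nb$ and $a_{21}\ge\varepsilon S_n\kappa$. Cutting a long product into blocks of length $n$ gives
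\[
\Lambda(b,\varepsilon\kappa)\ge\frac1n\,\E\arsinh\Bigl(\sqrt{\varepsilon/\gamma}\,\min\{S_n\kappa,\gamma S_nb\}\Bigr).
\]
For fixed $n$ the minimum is uniformly bounded, so
\[
\liminf_{\varepsilon\to0}\frac{\Lambda(b,\varepsilon\kappa)}{\sqrt\varepsilon}\ge\frac1{\sqrt\gamma}\Bigl(\gamma\beta-\limsup_{\varepsilon\to0}\frac1n\,\E|S_n(\kappa-\gamma b)|\Bigr).
\]
The conclusion follows from \ref{as.2}.
\end{proof}

\subsection{The Billiard Cocycle}
Until the end of Section~\ref{se.flats}, $f$ is the billiard map in $Q_L$ and $L$ is small. We set
\[
\lambda=\sqrt{2L/\pi},\qquad H=\log(1/\lambda),\qquad s=\sin\theta.
\]
Constants denoted by $C$, or implied by $O(\cdot)$, depend only on $P$ unless stated otherwise. Let $F\subset\Omega$ be the closed set of collisions with the flat sides, and let $\mu_F$ be the normalised restriction of $\mu$ to $F$. We have $\mu(F)=L/(2\pi+L)$, and $\theta$ has density $s/2$ under both $\mu$ and $\mu_F$. The time reversal $\iota(r,\theta)=(r,\pi-\theta)$ preserves $\mu$, $F$ and $s$, and $\iota f\iota=f^{-1}$.

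Write the collision point as $c+\bn$, where $\bn=\bn(\psi)$ is the outer normal and $c\in\partial(LP)$. Then $|c|\le L/2$ and $c\cdot\bn=\lambda^2V(\psi)/4$. The collision belongs to $F$ exactly when $\psi$ is a corner of $V$. Let $v$ be the outgoing velocity, let $\tau$ be the length of the next flight, and define
\[
k=\tau-s_0-s_1,\qquad g=c\cdot v,\qquad W=4\lambda^{-2}\,c\cdot\bn^\perp,
\]
where $\perp$ is the positive rotation by a right angle. Thus $|g|\le L/2$, $|W|\le\pi$, and $W=V'(\psi)$ outside $F$.

\begin{lemma}\label{le.geom}
We have $0\le k\le L/2$, and
\begin{gather}
|\theta_1-\theta_0|\le L,\qquad \psi_1-\psi_0=\theta_0+\theta_1\pmod{2\pi},\label{eq.twist}\\
k=\tfrac12\lambda^2s_1V(\psi_1)+g_1-g_0,\label{eq.cob}\\
\theta_n-\theta_0=-\tfrac12\lambda^2\sum_{j=1}^nW_j+O\Bigl(\frac{L(1+Ln^2)}{s_0}\Bigr),\qquad n\ge1.\label{eq.drift}
\end{gather}
\end{lemma}

\begin{proof}
The velocity of the flight is
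\[
v_0=\cos\theta_0\,\bn_0^\perp-s_0\bn_0=\cos\theta_1\,\bn_1^\perp+s_1\bn_1.
\]
Comparing directions gives the formula for $\psi_1-\psi_0$. From $c_1-c_0=\tau v_0-\bn_1+\bn_0$ we obtain
\begin{equation}\label{eq.comp}
(c_1-c_0)\cdot v_0=k,\qquad (c_1-c_0)\wedge v_0=\cos\theta_0-\cos\theta_1.
\end{equation}
The discs $c_0+\mathbb D$ and $c_1+\mathbb D$ lie in $Q_L$, so $\tau\ge2\max\{s_0,s_1\}$ and $k\ge|s_1-s_0|$. As $|c_1-c_0|\le L/2$, we get $k\le L/2$ and $|e^{i\theta_1}-e^{i\theta_0}|\le L/2$. This proves \eqref{eq.twist}.

Now substitute $v_0=v_1+2s_1\bn_1$ in the terms of \eqref{eq.comp} that contain $c_1$. The first identity becomes \eqref{eq.cob}, and the second becomes
\[
\cos\theta_1-\cos\theta_0=\tfrac12\lambda^2s_1W_1+c_0\wedge v_0-c_1\wedge v_1.
\]
Sum this over $n$ steps, and use $s_j=s_0+O(Ln)$ and
$\cos\theta_n-\cos\theta_0=-s_0(\theta_n-\theta_0)+O(L^2n^2)$, to obtain \eqref{eq.drift}.
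\end{proof}

Along an orbit, we lift $\psi_n$ to $\R$ so that the equality in \eqref{eq.twist} holds exactly.

To compute the derivative, consider a variation of the incoming ray. Let $x$ be the variation of its direction, and let $y$ be its transverse displacement at distance $s$ before the collision. Let $(x',y')$ be the same quantities for the outgoing ray, at distance $s$ after the collision. At the collision itself the displacement is $y+sx=\pm s\,dr$. On an arc, the mirror equation~\cite[Chapter~3]{CM06} gives, in unfolded coordinates,
\[
x'=x-\frac2s(y+sx)=-\Bigl(x+\frac2sy\Bigr),\qquad y'=(y+sx)+sx'=-y.
\]
On a flat side, $(x',y')=(x,y+2sx)$. The flight to the next reference point has length $k$ and adds $kx'$ to $y'$. Hence, up to sign, $Df$ is the shear cocycle $(\hat b,\hat k)$, where
\[
b=\frac2s,\qquad \hat b=b\,\one_{\Omega\setminus F},\qquad \hat k=k+2s\,\one_F.
\]
The change of coordinates is log-integrable, so it preserves Lyapunov exponents. Pesin's formula, which holds for these billiards~\cite{KS86} (see also~\cite{Ch91}), states that the entropy is the integral of the top exponent. Thus $h(L)=\Lambda(\hat b,\hat k)$.

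Almost every orbit has met an arc in the past. Indeed, a half-orbit that avoids the arcs is a half-orbit of the polygon bounded by the lines containing the flat sides, and it stays away from the vertices. It is therefore periodic~\cite{GKT95}, and periodic orbits in a polygon form a null set. When $P$ is a segment, such an orbit is perpendicular to the flat sides.

Let $u$ and $\hat u$ be the sections of the cocycles $(b,k+L^3)$ and $(\hat b,\hat k+L^3)$. The first one treats every collision as a collision with an arc, and $u$ is finite everywhere. The term $L^3$ only serves to keep the sections away from $0$. Define
\[
\zeta=bu,\qquad \zeta^*=\zeta\circ\iota,\qquad \hat\zeta=b\hat u,\qquad
\xi=\log\frac{4+\zeta^*+\hat\zeta}{\zeta^*+\hat\zeta+\zeta^*\hat\zeta}.
\]
We have $\zeta^*\ge2L^3$ and
\begin{equation}\label{eq.xi}
\log^+\frac4{\zeta^*+\hat\zeta}-\log(1+\zeta^*)\le\xi\le\log\Bigl(1+\frac4{\zeta^*}\Bigr).
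\end{equation}
In particular, $\xi$ is integrable.

\begin{proposition}\label{pr.split}
$\displaystyle h(L)=\E\log(1+\zeta)+\int_F\xi\,d\mu+O(L^{3/2})$.
\end{proposition}

\begin{proof}
Since $\E b=\pi$, Lemmas~\ref{le.section} and~\ref{le.upper} give $h(L)=\E\log(1+\hat b\hat u)+O(L^{3/2})$. Put $u^*=u\circ\iota$ and $w=u^*/(1+bu^*)$. As $k\circ\iota=k_{-1}$, equation \eqref{eq.inv} yields $u^*=k+L^3+w_1$. For $M=w+\hat u$ we then find
\begin{align*}
(1+\hat b\hat u)M_1&=u^*+\hat u+\hat b\,u^*\hat u+2s\,\one_F,\\
(1+bu^*)M&=u^*+\hat u+b\,u^*\hat u.
\end{align*}
The right-hand sides agree outside $F$, and their ratio on $F$ is $e^\xi$. Thus
\[
\log(1+\hat b\hat u)-\log(1+\zeta^*)+\log M_1-\log M=\xi\,\one_F.
\]
An integrable coboundary has zero mean, and $\zeta^*$ has the same law as $\zeta$. The result follows.
\end{proof}

\section{Contribution of the Arcs}\label{se.arcs}

Our aim here is to compute $\E\log(1+\zeta)$. By \eqref{eq.inv} and \eqref{eq.cob},
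\begin{equation}\label{eq.zeta}
\zeta_1=\frac{s_0}{s_1}\,\frac{\zeta_0}{1+\zeta_0}+\lambda^2V(\psi_1)+\frac{2(g_1-g_0+L^3)}{s_1}.
\end{equation}
Apply Lemma~\ref{le.section}(1) with $m=\lceil1/\lambda\rceil$. For $j\le m$ we have $s_{-j}\le s+C\lambda$, and \eqref{eq.cob} gives $\sum_{j\le m}k_{-j}\le C\lambda(s+\lambda)$. Therefore
\begin{equation}\label{eq.apriori}
\zeta\le C\lambda\Bigl(1+\frac\lambda s\Bigr).
\end{equation}
Set
\[
z=\zeta/\lambda,\qquad \Delta=|z-1|\,\one_{\{s>\lambda\}}.
\]
Then $\Delta\le C$. Near tangential collisions we use the elementary bounds
\begin{equation}\label{eq.graz}
\mu(s\le t)\le t^2,\qquad \E[s^{-1};s\le t]\le Ct,\qquad \E[s^{-2};s>t]\le C\log(2/t),\qquad 0<t<1.
\end{equation}

\subsection{Averaging}
We first show that the section is close to its averaged value unless $\theta/\pi$ is close to a rational number with small denominator.

\begin{lemma}\label{le.avg}
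At every point of $\Omega$,
\[
\Delta\le C\sum_{j\ge1}\frac1{j^2}\min\Bigl\{1,\frac{j\lambda}{|\sin j\theta|}\Bigr\}+C\,\one_{\{s<\lambda H^2\}}.
\]
In particular, $\E\Delta^2\le C\lambda$ and $\int\Delta^2\,d\mu_F\le C\lambda$.
\end{lemma}

\begin{proof}
We may assume $s_0\ge\lambda H^2$. Let $m_*=\lceil2H/\lambda\rceil$. For $-m_*\le n\le0$ we have $|s_n-s_0|\le s_0/2$ by \eqref{eq.twist}, so $z_n\le C$ by \eqref{eq.apriori}. Put $G=2g/(\lambda s)$, so that $G_n=O(\lambda/s_0)$. Dividing \eqref{eq.zeta} by $\lambda$ and using $|s_{n+1}-s_n|\le L$, we get for $-m_*\le n<0$
\begin{equation}\label{eq.euler}
z_{n+1}-G_{n+1}=z_n-G_n+\lambda\bigl(V(\psi_{n+1})-z_n^2\bigr)+O(\lambda^2/s_0).
\end{equation}
Hence $e=z-G-1$ satisfies
\[
e_{n+1}=(1-\alpha_n)e_n+\lambda\bigl(V(\psi_{n+1})-1\bigr)+O(\lambda^2/s_0),\qquad
\alpha_n=\lambda(1+z_n)\in[\lambda,C\lambda].
\]
Let $\Pi_m=\prod_{i=1}^m(1-\alpha_{-i})$ and $\Sigma_m=\sum_{n=0}^{m-1}(V(\psi_{-n})-1)$. Then
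\[
\Pi_m\le \exp(-\lambda m),\qquad 0\le\Pi_{m-1}-\Pi_m\le C\lambda\exp(-\lambda m),\qquad \Pi_{m_*}\le\lambda^2.
\]
Solving the recursion from time $-m_*$ and summing by parts, we obtain
\begin{equation}\label{eq.zS}
|z_0-1|\le C\lambda^2\sum_{m\ge1}\exp(-\lambda m)\,|\Sigma_m|+\frac{C\lambda}{s_0}.
\end{equation}

Since $V'$ has bounded variation, the Fourier coefficients of $V$ are $O(j^{-2})$. By \eqref{eq.twist}, we have $\psi_{-n}-\psi_{-n-1}=2\theta_0+O(Lm)$ for $0\le n<m$. Multiplying the sum below by $1-e^{-2ij\theta_0}$ makes it telescope up to an error $O(jLm^2)$, so for $j\ge1$
\[
\Bigl|\sum_{n=0}^{m-1}e^{ij\psi_{-n}}\Bigr|\le\min\Bigl\{m,\frac{Cj(1+\lambda^2m^2)}{|\sin j\theta_0|}\Bigr\}.
\]
Inserting this in \eqref{eq.zS} proves the pointwise bound. The last term of \eqref{eq.zS} is absorbed by the term $j=1$.

The $j$th minimum in the statement has norm at most $C\sqrt{j\lambda}$ in $L^2(d\theta)$. Minkowski's inequality and \eqref{eq.graz} give the two integral bounds.
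\end{proof}

\subsection{Resonant Zones}
The variance of the section can now be computed exactly.

\begin{proposition}\label{pr.var}
The constant $\mathcal R(P)$ is finite, and $\lambda^{-1}\E\Delta^2\to\mathcal R(P)$ as $L\to0$.
\end{proposition}

\begin{proof}
Fix an integer $K\ge2$. Let $\mathcal Z_K$ be the union of the zones $\{|\theta-\pi a/q|\le K\lambda/2\}$, over coprime $0<a<q\le K$. These are disjoint for small $L$.

Outside $\mathcal Z_K\cup\{s<\lambda H^2\}$ we have $|\sin j\theta|\ge jK\lambda/\pi$ for all $j\le K$. On this set, the $j$th minimum in Lemma~\ref{le.avg} has $L^2$ norm at most $C\sqrt{j\lambda/K}$ if $j\le K$, and at most $C\sqrt{j\lambda}$ otherwise. Therefore
\begin{equation}\label{eq.outside}
\limsup_{L\to0}\lambda^{-1}\E[\Delta^2;\Omega\setminus\mathcal Z_K]\le C/K.
\end{equation}

Now fix $a/q$ and a regular point $(\phi,\eta)$ such that $\phi$ is not a corner of $V_q$. Consider the orbit with $\psi_0=\phi$ and $\theta_0=\pi a/q+\lambda\eta/2$. We claim that $z_0\to Z_q(\phi,\eta)$ as $L\to0$.

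Interpolate linearly the three functions whose values at $t=\lambda n\le0$ are
\[
\psi_n-\frac{2\pi an}{q},\qquad \frac2\lambda\Bigl(\theta_n-\frac{\pi a}q\Bigr),\qquad z_n-G_n.
\]
By \eqref{eq.twist}, \eqref{eq.apriori} and \eqref{eq.euler}, they are uniformly bounded and uniformly Lipschitz on bounded time intervals. Let $(\phi(t),\eta(t),z(t))$ be any locally uniform subsequential limit. Then $\dot\phi=\eta$ by \eqref{eq.twist}, and $0\le z(t)\le C$. Summing \eqref{eq.euler} over blocks of $q$ consecutive collisions shows that $z(t)$ solves \eqref{eq.ric}.

Take a compact time interval on which $\phi(t)$ avoids the corners of $V_q$. For small $L$, all the corresponding collisions take place on arcs, so $W_n=V'(\psi_n)$. Summing in blocks of length $q$ in \eqref{eq.drift} gives $\dot\eta=-V_q'(\phi)$ on that interval. The function $\eta(t)$ is continuous and the initial point is regular, so corners are reached only with nonzero speed. Consequently $(\phi(t),\eta(t))$ is the solution of \eqref{eq.pend} through $(\phi,\eta)$. The uniqueness in Subsection~\ref{sse.res} gives $z(0)=Z_q(\phi,\eta)$, and the claim follows since $G_0\to0$.

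The set $F$ contributes $o(\lambda)$ to the integral of $\Delta^2$ over a zone. Outside $F$ we have $dr=d\phi$, and $d\theta=\lambda\,d\eta/2$. By bounded convergence, the integral of $\lambda^{-1}\Delta^2$ over the zone of $a/q$ tends to
\[
\frac1{8\pi}\sin\frac{\pi a}q\iint_{\T\times[-K,K]}(Z_q-1)^2\,d\phi\,d\eta.
\]
By Lemma~\ref{le.avg}, the sum of these limits is bounded independently of $K$, so $\mathcal R(P)<\infty$. Letting $K\to\infty$ and using \eqref{eq.outside} completes the proof.
\end{proof}

\subsection{A Quadratic Identity}
It remains to relate the mean expansion to this variance.

\begin{proposition}\label{pr.arcs}
$\E\log(1+\zeta)=\lambda-\frac12\mathcal R(P)\lambda^2+o(\lambda^2)$.
\end{proposition}

\begin{proof}
The function $\zeta$ is integrable by \eqref{eq.apriori}. Write $\rho=s_0/s_1$. Integrating \eqref{eq.zeta} gives
\begin{equation}\label{eq.second}
\E\frac{\zeta^2}{1+\zeta}=\lambda^2\,\E V(\psi)+2\,\E\Bigl[g_0\Bigl(\frac1{s_0}-\frac1{s_1}\Bigr)\Bigr]+\E\Bigl[(\rho-1)\frac{\zeta}{1+\zeta}\Bigr]+O(L^3).
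\end{equation}
Here $\E V(\psi)=1+O(L)$. Distinguishing the cases $s_0\le2L$ and $s_0>2L$ in \eqref{eq.graz}, we find $\E|s_0^{-1}-s_1^{-1}|=O(LH)$. So the second term on the right is $O(L^2H)$.

By time reversal, $(s_0,s_1)$ and $(s_1,s_0)$ have the same law. Hence
\[
2\,\E(\rho-1)=\E\frac{(s_0-s_1)^2}{s_0s_1}=O(L^2H).
\]
In the third term of \eqref{eq.second} we may therefore replace $\zeta/(1+\zeta)$ by $d=\zeta/(1+\zeta)-\lambda$. We always have $|\rho-1|\le L/s_1$.

On $\{s_0>\lambda\}$ we have $s_1\ge s_0/2$ and $|d|\le\lambda\Delta+C\lambda^2$. By the Cauchy--Schwarz inequality, \eqref{eq.graz} and Lemma~\ref{le.avg}, this set contributes $O(L\lambda^{3/2}H^{1/2})$. On $\{s_0\le\lambda\}$, the bound \eqref{eq.apriori} gives
\[
|d|\le C\min\{1,L/s_0\}\le C'\min\{1,L/s_1\},
\]
and the contribution is $O(L^2H)$ by \eqref{eq.graz}. Altogether,
\[
\E\frac{\zeta^2}{1+\zeta}=\lambda^2+o(\lambda^3).
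\]

Let $\chi=\log(1+\zeta)$, so that $\zeta^2/(1+\zeta)=4\sinh^2(\chi/2)\ge\chi^2$. On $\{s\le\lambda\}$ this quantity is at most $C(L/s)\min\{1,L/s\}$, whose integral is $O(L^2H)$. On $\{s>\lambda\}$ it equals $\chi^2+O(\lambda^4)$, and $\chi=\lambda z+O(\lambda^2)$. Using Lemma~\ref{le.avg} once more, we conclude that
\[
\E\chi^2=\lambda^2+o(\lambda^3),\qquad \E(\chi-\lambda)^2=\lambda^2\,\E\Delta^2+o(\lambda^3).
\]
Subtracting these equalities gives $\E\chi=\lambda-\frac12\lambda\,\E\Delta^2+o(\lambda^2)$. Now apply Proposition~\ref{pr.var}.
\end{proof}

\section{Contribution of the Flat Sides}\label{se.flats}

A collision with a flat side sends the section $\hat u$ far from its averaged value, and it takes about $1/\lambda$ collisions to come back. We must show that a second such collision rarely occurs in the meantime.

\subsection{Return Times}
Let $R\ge1$ be the first return time to $F$. Fix $T\ge1$ and put $m=\lfloor T/\lambda\rfloor$. Constants $C_T$ may depend on $T$, and $L$ is small in terms of $T$. Let $D(\theta)$ be the function associated with $m$ in Lemma~\ref{le.disc}.

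\begin{lemma}\label{le.track}
Let $t\ge H$, and consider a point of $F$ with $s_0\ge1/H$ and $D(\theta_0)\le t$. For $n\le\min\{m,R\}$,
\[
|\theta_n-\theta_0|\le C_TLt,\qquad |\psi_n-\psi_0-2n\theta_0|\le C_TLtn.
\]
\end{lemma}

\begin{proof}
Let $d_n=\max_{0\le j\le n}|\psi_j-\psi_0-2j\theta_0|$. For $1\le j<n$ we have $W_j=V'(\psi_j)$. This differs from $V'(\psi_0+2j\theta_0)$ by at most $Cd_{n-1}$, except when $\psi_0+2j\theta_0$ is within $d_{n-1}$ of a corner. By Lemma~\ref{le.disc}(1), there are at most $C(t+nd_{n-1})$ exceptional indices. The same lemma, applied to the mean-zero function $V'$, then gives
\[
\Bigl|\sum_{j=1}^nW_j\Bigr|\le C(t+nd_{n-1}).
\]
Since $Lm^2\le C_T$ and $1/s_0\le t$, equation \eqref{eq.drift} yields $|\theta_n-\theta_0|\le C_TL(t+nd_{n-1})$. By \eqref{eq.twist},
\[
d_n\le(1+C_TLm)\,d_{n-1}+C_TLt.
\]
Hence $d_n\le C_TLtn$ and $nd_{n-1}\le C_Tt$, which gives both estimates.
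\end{proof}

\begin{proposition}\label{pr.return}
We have
\[
\mu_F\bigl(R\le\lambda^{-1}H^{-3}\bigr)\le CH^{-2}\qquad\text{and}\qquad \mu_F(R\le T/\lambda)\le C_TH^{-1/8}.
\]
\end{proposition}

\begin{proof}
We fix the initial point on a flat side and estimate the probability of sets of initial angles $\theta$. The bounds will be uniform in that point.

For the first estimate, take $T=1$ and $t=H^4$. By Lemma~\ref{le.disc}(2) and \eqref{eq.graz}, the hypotheses of Lemma~\ref{le.track} fail with probability $O(H^{-2})$. If they hold and $R=n\le m$, then $\psi_0+2n\theta$ is within $CLtn$ of a corner. This has probability $O(Ltn)$, and the sum over $n\le\lambda^{-1}H^{-3}$ is $O(H^{-2})$.

For the second estimate, take $t=H^{3/2}$ and $J=\lfloor\lambda^{-1}H^{-7/8}\rfloor$. Call $\theta$ \emph{good} if $\sin\theta\ge1/H$, $D(\theta)\le t$, and
\begin{equation}\label{eq.good}
\operatorname{dist}(2j\theta,2\pi\mathbb Z)>\lambda H^{3/4}\qquad\text{for }1\le j\le J.
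\end{equation}
The remaining angles have probability at most $C_TH^{-1/8}$. Up to finitely many points, divide $(0,\pi)$ into $O(1/L)$ open intervals of length at most $L$. Let $I$ be one of them that contains a good angle. Then $s_0\ge1/(2H)$ on $I$, and $s_0/2\le s_j\le2s_0$ for $j\le m$.

For $1\le n\le m$, let $U$ be a component of the open set $I_n=\{\theta\in I:R\ge n\}$. On $U$, the collisions $1,\dots,n-1$ take place on fixed arcs, and the position $r_n$ is a $C^1$ function of $\theta$. We claim that
\begin{equation}\label{eq.speed}
n\le|dr_n/d\theta|\le C_Tm.
\end{equation}
Indeed, $|dr_n/d\theta|=x_n+y_n/s_n$, where $(x_1,y_1)=(1,s_0+k_0)$ and
\[
x_{j+1}=x_j+2y_j/s_j,\qquad y_{j+1}=y_j+k_jx_{j+1}.
\]
The sequence $y_j$ is nondecreasing and $y_j\ge s_0$, so $x_n\ge n$. We also get $x_{j+1}\le5my_j/s_0$, whence $y_{j+1}\le(1+5mk_j/s_0)y_j$. By \eqref{eq.cob},
\[
\frac m{s_0}\sum_{j<m}k_j\le C\Bigl(Lm^2+\frac{Lm}{s_0}\Bigr)\le C_T.
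\]
Therefore $y_n\le C_Ts_0$ and $x_n\le C_Tm$, which proves \eqref{eq.speed}.

It follows that $r_n$ maps $U$ monotonically onto a piece of the boundary of length at most $C_T\lambda$. Such a piece meets at most one flat side. Call $(n,U)$ \emph{critical} if it meets one. If $(n,U)$ is not critical, then $U$ is also a component of $I_{n+1}$. If it is critical, then:
\begin{enumerate}
\item the set $\{\theta\in U:R=n\}$ is an interval of length at most $L/n$;
\item $U\cap I_{n+1}$ has at most two components;
\item for every $\theta\in U$, the angle $\psi_n$ is within $C_T\lambda$ of a corner.
\end{enumerate}
In particular, the critical pairs, ordered by time and inclusion, form a rooted tree in which each vertex has at most two children.

Suppose that a good $\theta$ belongs to critical pairs at times $n<n'$, with the same corner in (3). If $n'-n\le J$, then Lemma~\ref{le.track} and \eqref{eq.twist} give
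\[
\operatorname{dist}\bigl(2(n'-n)\theta,2\pi\mathbb Z\bigr)\le C_T(\lambda+LtJ)\le C_T\lambda H^{5/8},
\]
contrary to \eqref{eq.good}. So a good angle belongs to at most $N$ critical pairs, with $N\le C(m/J+1)\le C_TH^{7/8}$. Consequently, at most $2^N$ critical pairs contain a good angle. By (1), the good angles in $I$ with $\lambda^{-1}H^{-3}<R\le m$ have measure at most $2^NL\lambda H^3$. Summing over $I$ gives at most $C2^N\lambda H^3\le\lambda^{1/2}$, because $N=o(H)$. Together with the first estimate, this completes the proof.
\end{proof}

\subsection{Expansion at a Flat Side}
We can now evaluate the second term in Proposition~\ref{pr.split}.

\begin{proposition}\label{pr.flats}
$\int\xi\,d\mu_F=\log(2/\lambda)+o(1)$.
\end{proposition}

\begin{proof}
The backward return time $R^-=R\circ\iota$ has the same law as $R$. The cocycles defining $u$ and $\hat u$ agree at the times $-j$ with $0<j<R^-$, and $s_{-j}\le s+Lj$. By Lemma~\ref{le.section}(2),
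\begin{equation}\label{eq.close}
|\hat\zeta-\zeta|\le\frac1{R^--1}+\frac Ls\qquad\text{if }R^-\ge2.
\end{equation}
Lemma~\ref{le.avg} shows that $\zeta/\lambda$ and $\zeta^*/\lambda$ tend to $1$ in $\mu_F$-probability. By \eqref{eq.close} and Proposition~\ref{pr.return}, where $T$ is arbitrary, so does $\hat\zeta/\lambda$. Hence $X=\xi-\log(2/\lambda)$ tends to $0$ in probability, and it suffices to prove uniform integrability.

By \eqref{eq.xi}, we have $X\le C$ when $\zeta^*\ge\lambda/2$. The complementary event has probability $O(\lambda)$ by Lemma~\ref{le.avg} and \eqref{eq.graz}, and there $X\le CH$ because $\zeta^*\ge2L^3$.

In the other direction, \eqref{eq.xi}, \eqref{eq.apriori} and \eqref{eq.close} give
\[
X\ge-C-2\log\frac1s-\log^+\frac1{\lambda R^-}.
\]
This also holds for $R^-=1$, since the first term on the left of \eqref{eq.xi} is nonnegative. The function $\log(1/s)$ is integrable and its law does not depend on $L$. Finally, Proposition~\ref{pr.return} yields
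\[
\int\log^+\frac1{\lambda R^-}\,d\mu_F\le H\cdot CH^{-2}+3\log H\cdot CH^{-1/8}\longrightarrow0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th.A}]
By Propositions~\ref{pr.split}, \ref{pr.arcs} and~\ref{pr.flats},
\[
h(L)=\lambda-\tfrac12\mathcal R(P)\lambda^2+\frac L{2\pi+L}\log\frac2\lambda+o(L).
\]
It remains to substitute $\lambda^2=2L/\pi$.
\end{proof}

\part{Applications}

We now turn to two ways of making an integrable billiard chaotic: inserting flat sides into a circle, and bending the sides of a polygon. In both cases we also consider the unit-speed flow. By Abramov's formula, its entropy is that of the billiard map divided by the mean free path. For a table $Q$, the mean free path is $\pi\operatorname{Area}(Q)/\operatorname{Length}(\partial Q)$; see~\cite{Ch97,CM06}.

\section{The Bunimovich Stadium}

Consider the stadium with semicircles of radius $1$ and flat sides of length $\ell$. It is the table $Q_{2\ell}$ associated with a segment $P$. Set $B=2\mathcal R(P)/\pi$.

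\begin{maincorollary}
As $\ell\to0$, the entropies of the billiard map and of the billiard flow in the stadium are, respectively,
\[
2\sqrt{\frac\ell\pi}+\frac\ell{2\pi}\log\frac\pi\ell-B\ell+o(\ell)
\qquad\text{and}\qquad
\frac{4\sqrt\ell}{\pi^{3/2}}+\frac\ell{\pi^2}\log\frac\pi\ell-\frac{2B}\pi\,\ell+o(\ell).
\]
The same expansions hold for the positive Lyapunov exponent of almost every orbit.
\end{maincorollary}

The first formula is Theorem~\ref{th.A} with $L=2\ell$. The second follows because the mean free path is $\pi/2+O(\ell)$. The last assertion follows from the ergodicity of the stadium~\cite{Bu79}.

In this case $V(\psi)=\frac\pi2|\cos\psi|$, and the potentials in \eqref{eq.pend} are explicit. Put $m=q$ if $q$ is odd and $m=q/2$ if $q$ is even. Then, up to a translation, $V_q$ is the $\pi/m$-periodic extension of
\[
\frac{\pi/(2m)}{\sin(\pi/(2m))}\cos\phi,\qquad |\phi|\le\frac\pi{2m}.
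\]
As $V_2$ is not constant, $Z_2$ is not identically $1$, and so $B>0$. We have not found a closed form for the series \eqref{eq.R}.

\section{Nearly Flat Dispersing Tables}

Let $Q^0$ be a polygon. We assume that it is rational, or that its billiard flow is ergodic. The second alternative holds for a generic polygon~\cite{KMS86}, and for every triangle with an angle irrational relative to $\pi$ by the recent preprint~\cite{OA26}.

Let $Q^\varepsilon$ be obtained by replacing each side of $Q^0$ with the inward graph of a smooth function $G_i^\varepsilon$. We assume that $G_i^\varepsilon$ vanishes at the endpoints, has negative second derivative, and satisfies $G_i^\varepsilon/\varepsilon\to G_i$ in $C^2$. We also assume that
\[
\mathcal K=\sum_i\int|G_i''|\,dr>0.
\]
Thus the total curvature of the sides of $Q^\varepsilon$ is asymptotic to $\varepsilon\mathcal K$.

\begin{maincorollary}
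As $\varepsilon\to0$, the entropy of the billiard flow in $Q^\varepsilon$ is asymptotic to
$\sqrt{\varepsilon\mathcal K/\operatorname{Area}(Q^0)}$.
\end{maincorollary}

For instance, for the diamond obtained from the unit square by giving each side curvature $\varepsilon$, the entropy is asymptotic to $2\sqrt\varepsilon$.

\begin{proof}
We verify \ref{as.1} and \ref{as.2}. Describe a variation just after a collision by its transverse displacement $x$ and the variation $y$ of its direction. Up to sign, the derivative of the billiard map is then the shear cocycle with
\[
b^\varepsilon=\tau,\qquad \varepsilon\kappa^\varepsilon=\frac{2\varkappa_1}{\sin\theta_1},
\]
where $\varkappa$ is the absolute value of the curvature~\cite[Chapter~3]{CM06}. As before, Pesin's formula identifies $\Lambda(b^\varepsilon,\varepsilon\kappa^\varepsilon)$ with the entropy of the map. Assumption \ref{as.1} holds, with $\beta$ the mean free path of $Q^0$.

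Identify the phase spaces by projecting each side of $Q^\varepsilon$ onto the corresponding side of $Q^0$. The invariant densities converge uniformly. Every finite orbit segment in $Q^0$ that avoids the vertices is the limit of the corresponding segments in $Q^\varepsilon$. Moreover, $\kappa^\varepsilon\le C/\sin\theta_1$ is uniformly integrable. Hence, for fixed $n$ and $\gamma$,
\[
\E|S_n(\kappa^\varepsilon-\gamma b^\varepsilon)|\longrightarrow\E|S_n(\kappa^0-\gamma\tau)|.
\]
The right-hand side refers to $Q^0$, and $\kappa^0$ is the value of $2|G_i''|/\sin\theta$ at the next collision. Take $\gamma=\mathcal K/\operatorname{Area}(Q^0)$. By the ergodic theorem, \ref{as.2} holds if $\kappa^0-\gamma\tau$ has zero mean on almost every ergodic component.

Suppose first that the flow is ergodic, so that the map is ergodic too. With respect to $\sin\theta\,dr\,d\theta$, the integrals of $\tau$ and $\kappa^0$ are $2\pi\operatorname{Area}(Q^0)$ and $2\pi\mathcal K$, as required.

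If $Q^0$ is rational, let $\Gamma$ be the finite group generated by the linear parts of the reflections in its sides. For almost every direction $v$, the flow on $Q^0\times\Gamma v$ is ergodic~\cite{KMS86}. The corresponding invariant measure of the map is $\sin\theta\,dr$ on each inward direction of $\Gamma v$. Its integral of $\tau$ is $|\Gamma|\operatorname{Area}(Q^0)$. On each side, exactly half of the directions in $\Gamma v$ point inwards, so its integral of $\kappa^0$ is $|\Gamma|\mathcal K$. The mean again vanishes.

By Theorem~\ref{th.B}, the entropy of the map is asymptotic to $\beta\sqrt{\gamma\varepsilon}$. Dividing by the mean free path gives the result.
\end{proof}

\appendix
\section{A Discrepancy Lemma}

We record the classical estimates for rotations that were used in Section~\ref{se.flats}. For $\theta\in(0,\pi)$ with $\theta/\pi$ irrational, let $a_1,a_2,\dots$ be the partial quotients of $\theta/\pi$, and let $q_0=1,q_1,\dots$ be the denominators of its convergents.

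\begin{lemma}\label{le.disc}
For $m\ge2$, set $D(\theta)=\sum_{q_i\le m}a_{i+1}$.
\begin{enumerate}
\item If $\varphi:\T\to\R$ has bounded variation, $\psi\in\T$ and $n\le m$, then
\[
\Bigl|\sum_{j=1}^n\varphi(\psi+2j\theta)-\frac n{2\pi}\int_\T\varphi\Bigr|\le D(\theta)\Var(\varphi).
\]
\item There is an absolute constant $C$ such that $\Leb\{D>t\}\le C(\log m)(\log t)/t$ for all $t\ge2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Denjoy--Koksma inequality~\cite{He79} states that the error in (1) is at most $\Var(\varphi)$ when $n=q_i$. The greedy algorithm writes any $n\le m$ as $\sum_{q_i\le m}n_iq_i$ with $0\le n_i\le a_{i+1}$, which proves (1).

Since $q_i\ge2^{(i-1)/2}$, only the first $O(\log m)$ partial quotients can appear in $D$. We have $\Leb\{a_i>x\}\le C/x$, uniformly in $i$~\cite{Kh64}, so $\int\min\{a_i,t\}\,d\theta\le C\log t$. If $D>t$, then the sum of these truncated partial quotients is at least $t$. Markov's inequality gives (2).
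\end{proof}

\begin{thebibliography}{99}

\bibitem{Be84} G. Benettin, \emph{Power-law behavior of Lyapunov exponents in some conservative dynamical systems}, Physica D \textbf{13} (1984), 211--220.

\bibitem{BS78} G. Benettin and J.-M. Strelcyn, \emph{Numerical experiments on the free motion of a point mass moving in a plane convex region: stochastic transition and entropy}, Phys. Rev. A \textbf{17} (1978), 773--785.

\bibitem{BZ07} F. P. Boca and A. Zaharescu, \emph{The distribution of the free path lengths in the periodic two-dimensional Lorentz gas in the small-scatterer limit}, Comm. Math. Phys. \textbf{269} (2007), 425--471.

\bibitem{BCL96} F. Borgonovi, G. Casati and B. Li, \emph{Diffusion and localization in chaotic billiards}, Phys. Rev. Lett. \textbf{77} (1996), 4744--4747.

\bibitem{Bu79} L. A. Bunimovich, \emph{On the ergodic properties of nowhere dispersing billiards}, Comm. Math. Phys. \textbf{65} (1979), 295--312.

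\bibitem{Ch91} N. I. Chernov, \emph{New proof of Sinai's formula for the entropy of hyperbolic billiard systems. Application to Lorentz gases and Bunimovich stadiums}, Funct. Anal. Appl. \textbf{25} (1991), 204--219.

\bibitem{Ch97} N. Chernov, \emph{Entropy, Lyapunov exponents, and mean free path for billiards}, J. Stat. Phys. \textbf{88} (1997), 1--29.

\bibitem{CM06} N. Chernov and R. Markarian, \emph{Chaotic Billiards}, Math. Surveys Monogr. 127, Amer. Math. Soc., 2006.

\bibitem{FM82} A. Freire and R. Ma\~n\'e, \emph{On the entropy of the geodesic flow in manifolds without conjugate points}, Invent. Math. \textbf{69} (1982), 375--392.

\bibitem{GKT95} G. Galperin, T. Kr\"uger and S. Troubetzkoy, \emph{Local instability of orbits in polygonal and polyhedral billiards}, Comm. Math. Phys. \textbf{169} (1995), 463--473.

\bibitem{He79} M. R. Herman, \emph{Sur la conjugaison diff\'erentiable des diff\'eomorphismes du cercle \`a des rotations}, Publ. Math. IH\'ES \textbf{49} (1979), 5--233.

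\bibitem{KS86} A. Katok and J.-M. Strelcyn, with F. Ledrappier and F. Przytycki, \emph{Invariant Manifolds, Entropy and Billiards; Smooth Maps with Singularities}, Lecture Notes in Math. 1222, Springer, 1986.

\bibitem{KMS86} S. Kerckhoff, H. Masur and J. Smillie, \emph{Ergodicity of billiard flows and quadratic differentials}, Ann. of Math. \textbf{124} (1986), 293--311.

\bibitem{Kh64} A. Ya. Khinchin, \emph{Continued Fractions}, University of Chicago Press, 1964.

\bibitem{OA26} OpenAI, \emph{Ergodicity of triangular billiards with an irrational angle}, preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem{Si70} Ya. G. Sinai, \emph{Dynamical systems with elastic reflections. Ergodic properties of dispersing billiards}, Russian Math. Surveys \textbf{25} (1970), no.~2, 137--189.

\bibitem{Wo85} M. Wojtkowski, \emph{Invariant families of cones and Lyapunov exponents}, Ergodic Theory Dynam. Systems \textbf{5} (1985), 145--161.

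\bibitem{Wo86} M. Wojtkowski, \emph{Principles for the design of billiards with nonvanishing Lyapunov exponents}, Comm. Math. Phys. \textbf{105} (1986), 391--414.

\end{thebibliography}

\end{document}
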